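\documentclass[10pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\sO}{\mathcal O}
\newcommand{\sK}{\mathcal K}
\newcommand{\sG}{\mathcal G}
\newcommand{\sM}{\mathcal M}
\newcommand{\sE}{\mathcal E}
\newcommand{\sW}{\mathcal W}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\SL}{\operatorname{SL}}
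\newcommand{\disc}{\operatorname{disc}}
\newcommand{\step}[1]{\smallskip\noindent\underline{\bf Step #1:}}

\begin{document}

\title[Embedding of affine surfaces in $\A^4$]{Embedding of smooth affine surfaces in affine four-space and generators of finite algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic zero. We prove that a smooth affine surface over $k$ has a closed embedding in $\A^4$ if and only if its Segre class $c_1^2-c_2$ vanishes. Thus the obstruction of Bloch, Murthy and Szpiro is the only one for surfaces. The proof rests on a local-global principle for pairs of generators of a finite algebra and on divisibility results in $K$-theory. As a second application, we show that every finite \'etale algebra over a smooth affine surface has two generators. This answers a question of Shukla and Williams for surfaces over $k$.
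\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two classical theorems form the background of this paper. By Whitney, a smooth manifold of dimension $d$ embeds in $\mathbb R^{2d+1}$, and even in $\mathbb R^{2d}$ ({\it the strong Whitney embedding theorem} \cite{Wh44}). A smooth affine variety $X$ of dimension $d$ over an algebraically closed field has a closed embedding in $\A^{2d+1}$ (see \cite{Ho75}, \cite{Ka91}, \cite{Sr91}). The algebraic analog of the strong theorem is false. Let $s_d(X)\in\CH^d(X)$ be the top Segre class, that is, the component of codimension $d$ of $c(T_X)^{-1}$. Bloch, Murthy and Szpiro \cite{BMS89} showed that $s_d(X)=0$ whenever $X$ embeds in $\A^{2d}$, and they found varieties with $s_d(X)\neq0$ in every dimension. On the other hand, Murthy \cite{Mu94} proved that $s_d(X)=0$ if and only if $\Omega_X$ is generated by $2d-1$ elements. So the vanishing of $s_d(X)$ removes the linear obstruction, and one is led to the following question.

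\begin{question}\label{Q}
Let $X$ be a smooth affine variety of dimension $d\geq2$ over an algebraically closed field. Suppose that $s_d(X)=0$. Does $X$ have a closed embedding in $\A^{2d}$?
\end{question}

Feller and van Santen \cite{FvS} extended the obstruction to embeddings in algebraic groups. Recently Fedorov \cite{Fe26} used zero-cycles to produce inequivalent embeddings in $\A^{2d+1}$.

This paper has two aims. The first is to answer Question~\ref{Q} for surfaces in characteristic zero. The second is to bound the number of generators of finite algebras over a surface. From now on $k$ is an algebraically closed field of characteristic zero.

\begin{theorem}(Theorem~\ref{embedding}) ({\it Strong Whitney theorem for affine surfaces})
Let $X$ be a smooth affine surface over $k$. Then $X$ has a closed embedding in $\A^4_k$ if and only if $c_1(X)^2=c_2(X)$ in $\CH^2(X)$.
\end{theorem}

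We deduce this from the following relative statement.

\begin{theorem}(Theorem~\ref{twogen}) ({\it Generation by two elements})\label{introgen}
Let $\Spec A$ be a smooth affine surface over $k$, and let $B$ be a finite, locally free and generically \'etale $A$-algebra. If the $B$-module $\Omega_{B/A}$ is cyclic, then the $A$-algebra $B$ is generated by two elements.
\end{theorem}

By First and Reichstein \cite{FR17}, a finite \'etale algebra over an affine $k$-variety of dimension $d$ has $d+1$ generators. Shukla and Williams asked whether this is sharp.

\begin{question}(\cite[Question 7.11]{SW21})\label{QSW}
Over a field containing $\sqrt{-1}$, and for a given $d$, is there a finite \'etale algebra over a smooth affine variety of dimension $d$ that needs $d+1$ generators?
\end{question}

They showed that, for $d\geq 2$ and over an algebraically closed field, no quadratic algebra does \cite[Proposition 7.14]{SW21}. For surfaces we remove the restriction on the degree.

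\begin{theorem}(Corollary~\ref{etale})
Every finite \'etale algebra over a smooth affine surface over $k$ is generated by two elements.
\end{theorem}

Let us describe the proof of Theorem~\ref{introgen}. We choose $u\in B$ such that $du$ generates $\Omega_{B/A}$, and then $v\in B$ such that the double points of $(u,v)$ form a torsion zero-cycle. This cycle is rationally equivalent to zero along some curve $C$, and we wish to cancel the double points along $C$. However, a curve on a surface crosses itself, and every crossing contributes a commutator in the $\A^1$-fundamental group of a configuration space. We show that these commutators are governed by the Milnor $K$-groups of $k(C)$ in degrees at least three (Proposition~\ref{magnus}). These groups are uniquely divisible. If the rational equivalence is chosen suitably (Proposition~\ref{symbol}), a single exponential series corrects all the crossings at once. A local-global principle (Theorem~\ref{localglobal}) then gives the generators.

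\begin{remark}
We add some comments on the scope of the results and on the origin of the techniques.
\begin{enumerate}
\item Theorem~\ref{embedding} applies to every smooth complete intersection surface in an affine space, to every affine open subset of an abelian surface, and to every smooth affine surface with $\CH^2=0$.
\item We do not treat Question~\ref{Q} for $d\geq3$ or in positive characteristic.
\item Replacing differential forms by exact ones, one at a time, is the method of Gromov and Eliashberg \cite{GE71}. Working over a fixed finite map goes back to \cite{EG92}. The automorphisms of Section~\ref{sec:conf} are variants of those of Gromov \cite{Gr89} and Winkelmann \cite{Wi90}, and the patching arguments follow Quillen \cite{Qu76} and Lindel \cite{Li81}. Proposition~\ref{magnus} is modelled on the Magnus expansion of a free group.
\end{enumerate}
\end{remark}

\section{Preliminaries}

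Here we fix notation and state the results from $K$-theory and $\A^1$-homotopy theory that we use.

\medskip
\noindent{\bf Conventions:} All rings are commutative $k$-algebras. Smooth surfaces are connected. If $\varpi$ is a uniformizer of a discrete valuation and $a$ is a unit, the tame symbol is normalized by $\partial\{a,\varpi\}=\bar a$.

\subsection{Milnor $K$-theory}
A {\it curve field} will mean either $k((z))$ or the function field of a curve over $k$. Such a field $F$ is $C_1$.
\begin{enumerate}
\item[(K1)] The group $K^M_j(F)$ is divisible for $j\geq2$ and uniquely divisible for $j\geq3$. This follows from the norm residue theorem \cite{Vo11}.
\item[(K2)] The cube of the fundamental ideal of the Witt ring of $F((\varpi))$ is zero. Hence $K_2^{MW}(F((\varpi)))=K_2(F((\varpi)))$.
\item[(K3)] Let $O=k[[x,y]]$, with fraction field $K$. By \cite[\S7]{Qu73}, the sequence
$$0\to K_2(O)\to K_2(K)\xrightarrow{\partial}\bigoplus_{\operatorname{ht}\mathfrak p=1}k(\mathfrak p)^\times\to\Z\to0$$
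is exact, where the last map is the sum of the valuations of the fields $k(\mathfrak p)\cong k((z))$. The group $K_2(O)$ is generated by symbols of units, so it is divisible. Therefore the subgroup $K_2(K)^0$ of elements all of whose tame symbols have valuation zero is divisible too.
\end{enumerate}

\subsection{Paths}
Let $Z$ be a scheme. A {\it path} over a ring $R$ is an element $\gamma(\lambda)\in Z(R[\lambda])$. It goes from $\gamma(0)$ to $\gamma(1)$. The {\it class} of a path over a field $K$ is its class in the fundamental groupoid of the simplicial set $Z(K[\Delta^\bullet])$. We compose classes from left to right. If this simplicial set is Kan, every morphism of the groupoid is the class of a path. In that case two paths have the same class exactly when some $H(\lambda,\mu)\in Z(K[\lambda,\mu])$ is a homotopy between them with fixed ends.

For $a,b\in K^\times$, let $\rho(a,b)$ be the loop in $\A^2\setminus0$ formed by the four linear paths
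$$(1,1)\to(1,b)\to(a,b)\to(a,1)\to(1,1).$$

\begin{proposition}(Morel, Asok--Hoyois--Wendt)\label{morel}
The rule $[a][b]\mapsto\rho(a,b)$ defines a homomorphism from $K_2^{MW}(K)$ to the fundamental group of $(\A^2\setminus0)(K[\Delta^\bullet])$.
\end{proposition}

\begin{proof}
By \cite[\S4.2]{AHW18}, this group is $\pi_1^{\A^1}(\A^2\setminus0)(K)$. The sheaf $\pi_1^{\A^1}(\A^2\setminus0)$ is abelian and strongly $\A^1$-invariant, and $\rho$ is a pointed map to it from $\mathbb G_m\wedge\mathbb G_m$. Every such map extends to $\mathbf K_2^{MW}$ by \cite[Theorem 3.37]{Mo12}.
\end{proof}

\subsection{Spaces of generators}
Let $B$ be a finite locally free $A$-algebra of rank $n$. For an $A$-algebra $R$, let $V_B(R)$ be the set of triples $(u,v,t)$, where $u,v$ generate the $R$-algebra $B\otimes_AR$ and $t\in R$. Then $V_B$ is an open subscheme of a vector bundle over $\Spec A$. The coordinate $t$ is auxiliary, and we omit it when it is zero.

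Put $E=(\A^2)^n$, and let $\Sigma\subset E$ be the set where two of the points $(u_i,v_i)$ coincide. For the split algebra we obtain
$$V=(E\setminus\Sigma)\times\A^1.$$
If $B$ is \'etale, then $V_B$ is the twist of $V$ by the associated torsor under the symmetric group $S_n$.

\section{Some divisibility results}

The first assertion below is a case of Krishna's theorem \cite{Kr19}. The same short argument gives both assertions.

\begin{proposition}\label{SK}
Let $\DD$ be a reduced affine $k$-algebra of pure dimension two. Then $SK_0(\DD)$ is torsion free and $SK_1(\DD)$ is divisible.
\end{proposition}

\begin{proof}
Let $\ell$ be a prime. The residue fields of $\DD$ have cohomological dimension at most two. So $K_1(\DD;\Z/\ell)$ agrees with \'etale $K$-theory, which is computed by the descent spectral sequence \cite[Theorems 1.2 and 1.3]{CM21}. The \'etale cohomology of $\DD$ vanishes above degree two. Hence
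$$|K_1(\DD)/\ell|\cdot|K_0(\DD)[\ell]|\leq|H^1_{\text{\'et}}(\DD,\mu_\ell)|=|\DD^\times/\ell|\cdot|\Pic(\DD)[\ell]|<\infty.$$
The group $SK_0(\DD)$ is generated by the classes of smooth points and is divisible \cite{Mu94}. So $K_0(\DD)[\ell]\to\Pic(\DD)[\ell]$ is onto. The inequality now forces $SK_0(\DD)[\ell]=0$ and $SK_1(\DD)/\ell=0$.
\end{proof}

Let $Y'=\Spec A'$ be a normal affine surface, possibly disconnected, which is finite over a smooth affine surface $Y$. Let $\Delta'\subset Y'$ be a reduced curve containing the singular points, and let $I$ be its ideal. A {\it chain} is an element of $\bigoplus_ck(c)^\times$, written additively, where $c$ runs over the integral curves not contained in $\Delta'$. If $f,g\in A'$ do not both vanish on such a curve, we write $\langle f,g\rangle$ for the chain $(g^{\operatorname{ord}_cf})_c$. Thus $\partial\{g,f\}=\langle f,g\rangle-\langle g,f\rangle$.

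\begin{proposition}\label{symbol}
Let $\delta\in A'$ and $w\in1+I$ be non-zero-divisors. Suppose that $V(\delta,w)$ is finite with cycle $NP'$, where $P'$ is reduced and $N\geq1$. Then there are $h_1,p\in1+I$, $h_2,q\in I$ and $\beta\in K_2(k(Y'))$ with the following properties.
\begin{enumerate}
\item The ideal $(h_1,h_2)$ is the ideal of $P'$, and $(p,q)=A'$.
\item The curve $C'=V(h_1p)$ is reduced, maps birationally onto its image in $Y$, and has no component in $V(\delta)$.
\item As chains, $\partial\beta=\langle\delta,w\rangle-N\langle h_1,h_2\rangle-N\langle p,q\rangle$.
\item Along each component of $\Delta'$ not contained in $V(\delta)$, the element $\beta$ is unramified and has reduction zero.
\end{enumerate}
\end{proposition}

\begin{proof}
As in \cite{BK18}, we use the double $\DD=A'\times_{A'/I}A'$. The second projection $\DD\to A'$ is split by the diagonal.

\step{1} Regard $P'$ as a set of smooth points on the first sheet. The regular sequence $(w,1),(\delta,\delta)$ shows that $N[P']=0$ in $SK_0(\DD)$. So $[P']=0$ by Proposition~\ref{SK}. By Serre's construction, the ideal of $P'$ is a quotient of a projective module $\mathcal P$ of rank two with $[\mathcal P]=2-[P']$. This module is stably free, hence free by Suslin's cancellation theorem \cite{Su77}.

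So the ideal of $P'$ has two generators. Their second components form a unimodular row over $A'$. Acting by $\SL_2(A')$, we may assume that the generators are $(h_1,1)$ and $(h_2,0)$. We replace $h_1$ by $h_1+rh_2$, where $r\in A'$ is general of large degree. By Bertini's theorem, $V(h_1)$ then has the properties in (2). The chain
$$z=\langle w,\delta\rangle-N\langle h_1,h_2\rangle$$
is supported on curves disjoint from $\Delta'$, and its divisor is zero. Let $\mathcal Z$ be the group of all chains with these two properties.

\step{2} Let $\DD_1$ be the localization of $\DD$ at the elements $(f,1)$, where $f\in1+I$ is a non-zero-divisor. Let $\mathcal H$ be the category of finitely generated modules killed by such an element. These modules are supported in the smooth locus, so there is a localization sequence
$$K_2(\DD_1)\to K_1(\mathcal H)\to K_1(\DD)\to K_1(\DD_1).$$
Put $SK_1'=\ker(SK_1(\DD)\to SK_1(A'))$. The ring $\DD_1$ is a product of fields and of a ring in whose radical lies the kernel of the projection to $A'$. Hence $SK_1(\DD_1)=SK_1(A')$, and the image of $K_1(\mathcal H)$ is $SK_1'$. This is a direct summand of $SK_1(\DD)$, so it is divisible.

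The filtration by dimension of support gives a surjection $K_1(\mathcal H)\to\mathcal Z$. Therefore $SK_1'$ maps onto
$$\mathcal Q=\mathcal Z/\partial K_2(\DD_1).$$
The duality $R\mathrm{Hom}(-,\DD)$ acts on $K_1(\DD)$ by $M\mapsto{}^tM^{-1}$. It acts trivially on chains, because it inverts an automorphism of $k(c)$ and also shifts the degree by one.

\step{3} By divisibility, the class of $z$ in $\mathcal Q$ is $2N$ times the image of a matrix $M$. By Step 2, it is $N$ times the image of $M\oplus{}^tM^{-1}$. This matrix is symplectic. Since $\dim\DD=2$, the elementary symplectic group is transitive on unimodular rows of even length at least four \cite{SV76}. So $M\oplus{}^tM^{-1}$ has the same class as a matrix in $\SL_2(\DD)$. Dividing by its second component, we may assume that its first row is $((p,1),(q,0))$. An elementary operation replaces $p$ by $p+rq$ with $r$ general, which gives (2).

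The class of this matrix is a Mennicke symbol \cite{Ba68}. Up to sign, it is the image of the automorphism $q$ of the object $A'/pA'$ of $\mathcal H$. Starting from $M^{-1}$ if necessary, we get
$$z=N\langle p,q\rangle+\partial\beta_1,\qquad\beta_1\in K_2(\DD_1).$$
We may subtract from $\beta_1$ its image in $K_2(A')$. Then $\beta_1$ restricts to zero on $\Delta'$, and $\beta=\{w,\delta\}+\beta_1$ satisfies (3) and (4).
\end{proof}

\section{Homotopy theory of configuration spaces}\label{sec:conf}

\subsection{Automorphisms}

\begin{definition}
A {\it family} consists of a finite-dimensional representation $\mathbb M$ of $S_n$ over $k$ and an $S_n$-equivariant automorphism $\Theta$ of $\mathbb M\times E\times\A^1$ over $\mathbb M$ which preserves $\mathbb M\times V$ and is the identity over $0$. For a ring $R$, let $\sG(R)$ be the set of all automorphisms $\Theta(p)$, where $\Theta$ is a family and $p\in\mathbb M\otimes R$. An {\it isotopy} over $R$ is an automorphism $\Gamma(\lambda)=\Theta(p(\lambda))\Theta(p(0))^{-1}$ with $p\in\mathbb M\otimes R[\lambda]$.
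\end{definition}

Products and inverses of families are families, so $\sG(R)$ is a group. Any finite number of its elements are values of one family. If $B$ is \'etale over $R$, then a family can be twisted. The twist acts on $V_B$, and its parameters lie in a projective $R$-module. We use the word isotopy in this case also.

\begin{lemma}\label{approx}
Let $\Theta$ be a family and let $e\geq0$. For large $N$, the formula
$$(r,r',f)\longmapsto\Theta(f^{-e}r+f^Nr')\,\Theta(f^{-e}r)^{-1}$$
defines a family with parameter space $\mathbb M\oplus\mathbb M\oplus k$.
\end{lemma}

\begin{proof}
This map and its inverse differ from the identity by $f^N$ times expressions whose poles along $f=0$ are bounded independently of $N$. So for large $N$ both are polynomial and equal to the identity at $f=0$.
\end{proof}

We say that $\Gamma'$ {\it approximates $\Gamma$ along $f$} if they are values of one family at parameters which are $f$-adically so close that Lemma~\ref{approx} applies. Then $\Gamma'\Gamma^{-1}$ is an automorphism without a pole along $f$.

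We shall meet the following ring. Let $T$ be a nonempty finite set of points on a smooth affine surface, and let $b$ define an integral curve which contains $T$ and is smooth along $T$. Let $S$ be the $b$-adic completion of the semilocal ring at $T$. It is a regular semilocal domain, hence factorial. Choose a function $x$ which separates the points of $T$ and is \'etale on the curve along $T$. By the Weierstrass preparation theorem, every $f\in S$ prime to $b$ is, up to a unit, a monic polynomial in $k[[b]][x]$. For this polynomial and all $j$ we have
\begin{equation}\label{weier}
k[[b]][x]/(f^j)=S/(f^j)=\prod_{y\in T}\widehat\sO_y/(f^j).
\end{equation}

\begin{proposition}\label{trans}
The group $\sG(R)$ acts transitively on $V(R)$ in each of the following cases. Here $F$ is any field containing $k$.
$$(1)\ R=F[x_1,\dots,x_r];\quad(2)\ R=F[[\varpi]][\lambda];\quad(3)\ R=S[1/b][\lambda];\quad(4)\ R=F[a^{\pm1},\lambda].$$
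\end{proposition}

\begin{proof}
(1) Translation of $t$ and the shear $u\mapsto u+cv$ are families. So are $v\mapsto v+\disc(u)\,p$ and $u\mapsto u+\disc(v)\,p$, where $p\in k^n$ and $\disc(u)=\prod_{i\neq j}(u_i-u_j)$.

We need one more family. In the space of polynomial maps $\tau\colon\A^1\to E$ of degree at most $N$, let $Z_N$ consist of those which meet $\Sigma$ or whose coefficient in degree $N$ lies in $\Sigma$. It is closed, because $\Sigma$ is a cone and $\mathbb P^1$ is proper. Let $\mathbb I$ be a finite-dimensional $S_n$-stable space generating its ideal. For such a map $\tau$ and $m\in\mathbb I$, consider
\begin{equation}\label{flow}
(x,t)\longmapsto\bigl(x+\tau(t+c)-\tau(t),\ t+c\bigr),\qquad c=m\bigl(\tau+x-\tau(t)\bigr).
\end{equation}
The polynomial $\tau+x-\tau(t)$ is unchanged by \eqref{flow}, so the parameter $(\tau,-m)$ gives the inverse. If $c\neq0$, this polynomial avoids $\Sigma$. Hence \eqref{flow} preserves $V$ and is a family.

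Fix $v^*\in k^n$ with distinct entries and put $\sigma^*=(0,v^*)$. Let $(u,v)\in V(R)$. After a shear we have $\disc(u)\neq0$. If $r=0$, we move $v$ to $v^*$ and then $u$ to $0$. If $r>0$, a linear change of variables makes $\disc(u)$ monic in $x_r$, up to a constant. We add $\disc(u)x_r^jv^*$ to $v$, with $j$ large. The result is a polynomial $\tau$ in $x_r$, of degree $N$ say, whose leading coefficient is a nonzero constant multiple of $\sigma^*$. It avoids $Z_N$ at every point of $\Spec F[x_1,\dots,x_{r-1}]$. So $m(\tau)=1$ for some $m\in\mathbb I\otimes F[x_1,\dots,x_{r-1}]$. The parameter $(\tau,x_rm)$ carries $(\tau(0),0)$ to $(\tau(x_r),x_r)$. We conclude by induction on $r$.

(2) and (3). Let $\sigma\in V(R)$. By (1), we have $\sigma=\Gamma\sigma^*$ with $\Gamma\in\sG(R[1/f])$. Here $f=\varpi$ in case (2), and $f$ is as in \eqref{weier} in case (3). Put $R_0=F[\varpi,\lambda]$ or $R_0=k((b))[x,\lambda]$ respectively. Then $R_0/(f^j)=R/(f^j)$ for all $j$. By Lemma~\ref{approx}, we can write $\Gamma=\Gamma_1\Gamma_0$ with $\Gamma_1\in\sG(R)$ and $\Gamma_0\in\sG(R_0[1/f])$. Now $\Gamma_1^{-1}\sigma=\Gamma_0\sigma^*$ lies in $V(R)\cap V(R_0[1/f])=V(R_0)$, and (1) applies.

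(4) By (1), we have $\Gamma\sigma=\sigma^*$ for some $\Gamma\in\sG(F((a))[\lambda])$. Let $\Gamma_0\in\sG(R)$ approximate $\Gamma$ along $a$. Then $\Gamma_0\sigma\in V(F[a,\lambda])$, and (1) applies again.
\end{proof}

For a field $K$, the simplicial set $V(K[\Delta^\bullet])$ is thus a homogeneous space under a simplicial group, so it is Kan. Over a field, a complete discrete valuation ring or $S[1/b]$, every path starting at $\sigma$ has the form $\Gamma\sigma$ for an isotopy $\Gamma$. If $\gamma$ is a path ending at $\sigma$, then the single path $\Gamma(\lambda)\gamma(\lambda)$ represents $\gamma$ followed by $\Gamma\sigma$. This is seen from the square $\Gamma(\mu)\gamma(\lambda)$.

\subsection{A local-global principle}
Let $\sO$ be a complete discrete valuation ring with fraction field $\sK$. A class of paths over $\sK$ is {\it integral} if it contains a path over $\sO$. By the last paragraph, the integral classes form a subgroupoid. For two classes with the same origin and with ends in $V(\sO)$, we write $\gamma\sim\gamma'$ if $\gamma'$ is $\gamma$ followed by an integral class. If $\Gamma\sigma$ ends in $V(\sO)$ and the isotopy $\Gamma'$ approximates $\Gamma$, then $\Gamma'\sigma\sim\Gamma\sigma$. At a height one prime of a regular ring, these notions refer to the completed local ring.

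\begin{lemma}\label{pole}
Let $R$ be a Dedekind domain and $B$ a finite \'etale $R$-algebra. Let $\varpi\in R$ be a prime element such that $B$ splits modulo $\varpi$. Let $\gamma$ be a path in $V_B$ over $R[1/\varpi]$, with ends in $V_B(R)$, whose class is integral at $\varpi$. Then $\gamma$ is homotopic with fixed ends to a path over $R$.
\end{lemma}

\begin{proof}
Over $\sK$ there is a homotopy with fixed ends from $\gamma$ to a path $\gamma_1$ over $\sO$. By Proposition~\ref{trans}(1), it equals $\Xi(\lambda,\mu)\sigma^*$ for some $\Xi=\Theta(p(\lambda,\mu))$. Put
$$\omega_p(\lambda)=\Xi(\lambda,1)\cdot\Xi(0,1-\lambda)^{-1}\Xi(0,0)\cdot\Xi(1,\lambda)^{-1}\Xi(1,0)\cdot\Xi(\lambda,0)^{-1}.$$
The two middle factors fix $\sigma^*$, so $\omega_p\gamma=\gamma_1$. Moreover $\omega_p(0)=\omega_p(1)=1$ for every parameter $p$. Choose a parameter $p'$ of the twisted family over $R[1/\varpi][\lambda,\mu]$ which is close to $p$. Then $\omega_{p'}\gamma$ has no pole along $\varpi$ and is congruent to $\gamma_1$ modulo $\varpi$. So it is a path over $R$. The required homotopy is $\omega_{\nu p'}\gamma$, with parameter $\nu$.
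\end{proof}

Let $Y=\Spec A$ be a smooth affine surface and $B$ a finite locally free $A$-algebra. Let $C=V(h)$ be a reduced principal curve. Assume that $B$ is \'etale at every point of $C$ and split at every generic point $c$ of $C$. We write $\sO_c$ and $\widehat\sO_y$ for the completed local rings of $Y$ at $c$ and at a closed point $y$. Their fraction fields are $\sK_c$ and $K_y$.

\begin{theorem}\label{localglobal}
Let $\sigma\in V_B(A[1/h])$. For each $c$, let $\xi_c$ be a path over $\sK_c$ from $\sigma$ to a point of $V_B(\sO_c)$. Suppose that for each closed point $y\in C$ there is a path $\ell_y$ over $K_y$, from $\sigma$ to a point of $V_B(\widehat\sO_y)$, such that
\begin{enumerate}
\item $\ell_y\sim\xi_c$ at each height one prime of $\widehat\sO_y$ lying over some $c$, and
\item $\ell_y$ is integral at all other height one primes.
\end{enumerate}
Then $B$ is generated by two elements.
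\end{theorem}

\begin{proof}
We may assume that $C\neq\emptyset$. Put $R=(1+hA)^{-1}A$. Then $B$ is \'etale over $R$, and $R[1/h]$ is a Dedekind domain. We shall construct a path over $R[1/h]$ from $\sigma$ to a point of $V_B(R)$.

\step{1} Each $\xi_c$ comes from an isotopy. We approximate these isotopies along $h$ by one isotopy $\Gamma_0$ over $R[1/hf_0]$, where $f_0\in A$ is prime to $h$. Choose a nonempty finite set $T_0\subset C$ such that, at all other points $y\in C$, the function $f_0$ is a unit and $\Gamma_0(1)\sigma\in V_B(\widehat\sO_y)$. For $y\notin T_0$ we replace $\ell_y$ by $\Gamma_0\sigma$ and put $f_y=1$. For $y\in T_0$ we choose $f_y\neq0$ such that $\ell_y$ comes from an isotopy over $\widehat\sO_y[1/f_y]$.

Take the normalization of $Y$ in a Galois extension splitting $B$, chosen \'etale over $C$. On it, take a general function of large degree vanishing at one point above each point of $T_0$, and let $b\in A$ be its norm. By Bertini's theorem, the zero curve of this function is integral and maps birationally onto $V(b)$, and $V(b)$ is smooth along the finite set $T=V(b)\cap C$. Also $b$ is prime to every $f_y$. Let $S$ be the $b$-adic completion of $R$. This is a ring as in \eqref{weier}. The algebra $B$ is \'etale and generically split over the regular ring $S/(b)$, so it splits over $S$.

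The element $f_0$ is a unit in $R[1/b]/(h)$. So we can approximate $\Gamma_0$ along $h$ by an isotopy $\Gamma$ over $R[1/bh]$. Then $\sigma_1=\Gamma(1)\sigma$ lies in $V_B(R[1/b])$, and $\Gamma\sigma\sim\xi_c$ for all $c$.

\step{2} Choose $f\in S$ prime to $b$ and divisible by $hf_y$ in $\widehat\sO_y$ for all $y\in T$. By \eqref{weier}, we can approximate the isotopies defining the $\ell_y$, for $y\in T$, along $f$ by one isotopy $\Gamma_S$ over $S[1/f]$. Then $\sigma_2=\Gamma_S(1)\sigma$ lies in $V(S)$.

The path $\Gamma_S(\lambda)\Gamma(1-\lambda)\sigma$ over $S[1/bf]$ goes from $\sigma_1$ to $\sigma_2$. By (1) and (2), its class is integral at every prime factor of $f$. We apply Lemma~\ref{pole} to these primes in turn, and obtain a homotopic path over $S[1/b]$. By Proposition~\ref{trans}(3), this path is $G\sigma_1$ for an isotopy $G$ over $S[1/b]$.

\step{3} Approximate $G$ along $b$ by an isotopy $G'$ over $R[1/b]$. Then
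$$\sigma_3=G'(1)\sigma_1\in V_B(R[1/b])\cap V_B(S)=V_B(R).$$
The path $G'\Gamma\sigma$ over $R[1/bh]$ goes from $\sigma$ to $\sigma_3$. At the prime $b$ we have $G'\Gamma\sigma\sim G\Gamma\sigma$. The latter path has the same class as $\Gamma_S\sigma$, which is integral at $b$. So Lemma~\ref{pole} gives a path $\gamma$ over $R[1/h]$ from $\sigma$ to $\sigma_3$.

\step{4} Choose $g\in1+hA$ such that $\gamma$ is a path over $A[1/gh]$ and $\sigma_3\in V_B(A[1/g])$. For large $N$, choose $\lambda_0\in g^NA$ with $1-\lambda_0\in h^NA$. Then $\gamma(\lambda_0)$ has no pole along $g$ and is congruent to $\sigma$ modulo $g$. It also has no pole along $h$ and is congruent to $\sigma_3$ modulo $h$. Hence $\gamma(\lambda_0)\in V_B(A)$.
\end{proof}

\subsection{Loops and symbols}

\begin{lemma}\label{steinberg}
Let $K$ be a field and $\sigma\in V(K)$. Let $\phi(a_1,a_2;\lambda)$ be a loop at $\sigma$ over $K[a_1^{\pm1},a_2^{\pm1}]$. Suppose that $\phi(c,1)$ and $\phi(1,c)$ have trivial class for all $c\in K^\times$. Then $[c_1][c_2]\mapsto\phi(c_1,c_2)$ defines a homomorphism on $K_2^{MW}(K)$.
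\end{lemma}

\begin{proof}
Take $N$ larger than the orders of the poles of $\phi$. Let $Q$ be the variety $a_1^Nx_1+a_2^Nx_2=1$, and put $l=a_1^Nx_1$. The formulas
$$H_2=\phi(a_1,a_2;\nu l)\ \text{ on }\{a_2\neq0\},\qquad H_1=\phi(a_1,a_2;1-\nu(1-l))\ \text{ on }\{a_1\neq0\}$$
are regular, and take the value $\sigma$ on $a_1=0$ and $a_2=0$ respectively. At $\nu=1$ they glue to a morphism $\Phi\colon Q\to V$. At a point $x$ of $Q$, each $H_i(x)$ is a path from $\sigma$ to $\Phi(x)$. Where both are defined, $H_2(x)H_1(x)^{-1}=\phi(a_1,a_2)$.

The map $Q\to\A^2\setminus0$ is a $\mathbb G_a$-torsor, so it induces a trivial Kan fibration of singular simplicial sets. Lift $\rho(c_1,c_2)$ to a loop in $Q$ at a fixed point $x_0$. Each side lies in some $\{a_i\neq0\}$. If it goes from $x$ to $x'$, its image under $\Phi$ has the class $H_i(x)^{-1}H_i(x')$. So the image of the loop is
$$H_1(x_0)^{-1}\,\phi(1,c_2)^{-1}\,\phi(c_1,c_2)\,\phi(c_1,1)^{-1}\,\phi(1,1)\,H_1(x_0).$$
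This is a fixed conjugate of $\phi(c_1,c_2)$. Now apply Proposition~\ref{morel}.
\end{proof}

Let $\sO$ be a complete discrete valuation ring with uniformizer $\varpi$ and fraction field $\sK$. Assume that its residue field $F$ is a curve field. Let $\sigma_0\in V(\sO)$, and let $\pi$ be the group of classes of loops at $\sigma_0$ over $\sK$.

A {\it tube} at $\sigma_0$ is a morphism $\tau\colon\A^2\setminus0\to V$ over $\sO$, together with $b_0\in\sO$ such that $\tau(1,b_0)=\sigma_0$. Let $(\tau_e)_{e\in\sE}$ be a finite collection of tubes. We write $\gamma_e(a,b)\in\pi$ for the image of $\rho(a,b)$ under $\tau_e$, with its base point moved along the line $\{1\}\times\A^1$. By Proposition~\ref{morel} and (K2), we get a homomorphism from a free product
$$\gamma\colon\sW(\sK)=\mathop{\ast}_{e\in\sE}K_2(\sK)\longrightarrow\pi.$$
We now give a formula for $\gamma(W)$ up to $\sim$. Put
$$\sM=\bigoplus_{j\geq0}\ \bigoplus_{(e_j,\dots,e_0)}K^M_{2j+1}(F),$$
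where $e_i\in\sE$, and $e_1\neq e_0$ if $j\geq1$. By (K1), the summands with $j\geq1$ are $\Q$-vector spaces. For $a\in F^\times$, let $m_e(a)$ be the element $a$ of the summand indexed by $(e)$. For $\theta\in K_2(F)\otimes\Q$, let $x_e(\theta)$ be the operator which multiplies by $\theta$ and puts $e$ in front of the index. It is zero on the summand indexed by $(e)$. For fixed $e$ these operators commute, and $x_e(\{f,g\})^2=0$.

For $\alpha\in K_2(\sK)$, choose a unit $a$ lifting $\partial\alpha$. Let $\bar\alpha\in K_2(F)$ be the reduction of $\alpha-\{a,\varpi\}$. It does not depend on $a$. We let the $e$-th factor of $\sW(\sK)$ act on $\sM$ by
\begin{equation}\label{action}
\alpha(m)=\exp\bigl(x_e(\bar\alpha)\bigr)m+m_e(\partial\alpha).
\end{equation}
This action is compatible with extensions of $\sO$ having the same uniformizer.

\begin{proposition}\label{magnus}
The group $\sW(\sK)$ acts transitively on $\sM$. If $W(0)=W'(0)$, then $\gamma(W)\sim\gamma(W')$.
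\end{proposition}

\begin{proof}
The translations induced by $\sW(\sK)$ include the $m_e(a)$ and are stable under the operators $1+x_e(\{f,g\})$. This proves transitivity.

By an {\it expression} we mean a product of loops $\gamma_e(f,g)^{\pm1}$, where $f$ and $g$ are variables or constants. It is {\it pointed} in a variable if it is trivial whenever that variable equals $1$. Apply Proposition~\ref{trans}(4) to the restrictions of the tubes to the two standard charts. It shows that every side of every rectangle comes from an isotopy over the Laurent polynomial ring. So an expression is represented by a single loop over that ring. By Lemma~\ref{steinberg} and (K2), we obtain the following.
\begin{itemize}
\item[$(*)$] If an expression is pointed in two variables, then as a function of these variables it factors through a homomorphism $K_2(\sK)\to\pi$.
\end{itemize}
Identify $\sO$ with $F[[\varpi]]$. Let $\pi_F$ be the group generated by the $\gamma_e(f,g)$ with $f,g\in F^\times$. Let $M$ be the group generated by the $\pi_F$-conjugates of the $\gamma_e(a,\varpi)$ with $a\in F^\times$.

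\step{1} The group $M$ is abelian. Indeed, for $g,g'\in\pi_F$ the commutator
$$[\,g\gamma_e(a,t)g^{-1},\ g'\gamma_{e'}(a',t')g'^{-1}\,]$$
is pointed in all four variables. Put $t=t'=\varpi$. Since $2\{\varpi,\varpi\}=0$, the commutator has order at most two by $(*)$. As a function of $a,a'\in F^\times$, it factors through a homomorphism on the divisible group $K_2(F)$. The image is divisible and killed by two, so it is trivial.

\step{2} Write $[x,y]=xyx^{-1}y^{-1}$. For arguments in $F^\times$, the iterated commutator
$$[\gamma_{e_j}(f_j,g_j),[\ \cdots,[\gamma_{e_1}(f_1,g_1),\gamma_{e_0}(a,\varpi)]\cdots]]$$
lies in $M$ and is pointed in each of its $2j+1$ variables. By $(*)$, it is multiplicative in each variable and satisfies the Steinberg relation in each pair. So these commutators define a homomorphism $\iota\colon\sM\to M$. The image of each $\gamma_e$ is abelian. Hence, for $f,g,a\in F^\times$,
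\begin{equation}\label{conj}
\gamma_e(f,g)\,\iota(m)=\iota\bigl(m+x_e(\{f,g\})m\bigr)\,\gamma_e(f,g),\qquad\gamma_e(a,\varpi)\,\iota(m)=\iota(m+m_e(a)).
\end{equation}

\step{3} We claim that $\gamma(W)\iota(m)\sim\iota(W(m))$ for all $W$ and $m$. The case $m=0$ proves the proposition.

Every $y\in1+\varpi\sO$ is a product of elements $1-\varpi f$ with $f\in\sO^\times$, and $\{1-\varpi f,\varpi\}=\{f,1-\varpi f\}$. So $\{y,\varpi\}$ is a sum of symbols of units. It also follows that $K_2(\sK)$ is generated by the symbols occurring in \eqref{conj} and by the symbols $\{f,y\}$ with $f\in\sO^\times$ and $y\in1+\varpi\sO$. It is enough to check the claim on these generators. For the former it follows from \eqref{conj}, because $\gamma_e(f,g)$ is integral.

A symbol $\{f,y\}$ acts trivially on $\sM$. Write $\iota(m)=\mu(\varpi)$, where $\mu(t)$ is an expression which is pointed in $t$ and whose constants are units. The expression
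$$\mu(t)^{-1}\gamma_e(f,y)\,\mu(t)\,\gamma_e(f,y)^{-1}$$
is pointed in $y$ and $t$, and it is integral when both are units. By $(*)$, its value at $(y,\varpi)$ is a product of such values, so it is integral. Thus $\gamma_e(f,y)\iota(m)\sim\iota(m)$.
\end{proof}

\section{Generators of finite algebras}

\begin{theorem}\label{twogen}
Let $Y=\Spec A$ be a smooth affine surface over $k$, and let $B$ be a finite, locally free and generically \'etale $A$-algebra. If $\Omega_{B/A}$ is a cyclic $B$-module, then $B$ is generated by two elements.
\end{theorem}

\subsection{The first generator and the tubes}
Let $n$ be the rank of $B$. Since $\Omega_{B/A}$ is cyclic and $k$ is infinite, $B$ has one generator locally on $Y$. Polynomials can be integrated in characteristic zero, so the $A$-linear map $d\colon B\to\Omega_{B/A}$ is onto. Choose $u\in B$ such that $du$ generates $\Omega_{B/A}$. Then $(u,v)$ generates $B$ at a point of $Y$ as soon as it separates the points of the fiber.

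After completion at a closed point, the kernel of $d$ contains the idempotents. So its elements take arbitrary values on the points of any fiber. We add to $u$ a general $k$-linear combination of generators of this kernel. A dimension count and Bertini's theorem give the following.
\begin{itemize}
\item No four points of a fiber have the same value of $u$.
\item Let $D$ be the scheme of unordered pairs of distinct points in a fiber with the same value of $u$. Outside a finite subset of $Y$, it lies over the \'etale locus and is a smooth curve mapping isomorphically onto its image.
\end{itemize}
The scheme $D$ is finite over $Y$, because $\Spec B\to Y\times\A^1$ is finite and unramified. If $D$ is a finite set, any $v$ separating its pairs proves the theorem. So we assume that $\dim D=1$. Let $D_Y$ be the one-dimensional part of its image in $Y$.

Let $Y'=\Spec A'$ be the normalization of $Y$ in the $S_n$-torsor of orderings of the generic fiber. An element $v\in B$ gives functions $v_1,\dots,v_n\in A'$. Choose a general $v^0\in B$, and put
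$$\sigma_0=(u,v^0),\qquad\delta=u_1-u_2,\qquad s_0=v^0_1-v^0_2,\qquad\mathfrak d=\prod_{\{i,j\}\neq\{1,2\}}(u_i-u_j)^2.$$
With $\varepsilon=(\frac12,-\frac12,0,\dots,0)$, define
$$\eta=\frac{\mathfrak d\,\varepsilon+\delta\,u}{\mathfrak d+\delta^2},\qquad v(a)=v^0+(a-1)s_0\eta,\qquad\chi(a)=\prod_{i\leq2<j}\frac{v_i(a)-v_j(a)}{v_i(0)-v_j(0)},$$
\begin{equation}\label{tube}
\tau(a,b)=\bigl(u+(bs_0-\delta)\chi(a)\,\varepsilon,\ v(a)\bigr),\qquad b_0=\delta/s_0.
\end{equation}
Above a generic point of $D_Y$, exactly one of $\mathfrak d$ and $\delta$ vanishes. Since $v^0$ is general, none of the denominators above vanishes there. Hence there is a curve $\Delta\subset Y$, meeting every component of $D_Y$ and containing none, with the following property. Outside $\Delta$, the algebra $B$ is \'etale, $D$ is smooth and isomorphic to $D_Y$, and all these denominators and their conjugates are units.

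\begin{lemma}\label{tubes}
Over $Y\setminus\Delta$, formula \eqref{tube} defines a tube at $\sigma_0$. It depends only on the unordered pair $\{1,2\}$.
\end{lemma}

\begin{proof}
The formula is invariant under $S_2\times S_{n-2}$, and $\tau(1,b_0)=\sigma_0$. We have $\eta_1-\eta_2=1$, so $v_1(a)-v_2(a)=as_0$. For $a=0$, the first coordinates of the points $1$ and $2$ differ by $bs_0$. So these two points coincide only at $a=b=0$.

Suppose that another pair $\{i,j\}$ coincides. If one of its indices is at most two, then $\chi(a)=0$. So in every case $u_i=u_j$. Then $\mathfrak d=0$ and $\eta_i=\eta_j$. Hence $v_i(a)-v_j(a)=v^0_i-v^0_j\neq0$, a contradiction.
\end{proof}

\subsection{A torsion cycle of double points}
Let $D'\subset Y'$ be the union of those curves above $D_Y$ on which $\delta$ vanishes. Let $\Delta'$ be the union of the other curves above $D_Y$ and of the preimage of $\Delta$, and let $I$ be its ideal. Outside $\Delta'$ we have $V(\delta)=D'$ as schemes.

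\begin{lemma}\label{torsion}
There are $v\in B$, $w\in1+I$, $N\geq1$ and a finite set $P'\subset D'\setminus\Delta'$, mapping bijectively onto a set $P\subset Y$, with the following properties.
\begin{enumerate}
\item The pair $\sigma=(u,v)$ generates $B$ outside $P$. The difference $s=v(x)-v(x')$, for $\{x,x'\}\in D$, has a simple zero at each point of $P$.
\item The cycle of $V(\delta,w)$ is $NP'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak a\subset A$ be the ideal of the finite set where $\Delta$ meets the image of $D$. Let $\bar D$ and $\bar D'$ be the normalizations of $D_Y$ and $D'$. Let $\widetilde D\to\bar D$ be the \'etale double cover given by the ordered pairs. Away from $V(\mathfrak a)$, the difference map from $B$ to the anti-invariant functions on $\widetilde D$ is onto, and so is $I\to\sO(\bar D')$. So we can choose $m$ with two properties. Every anti-invariant function in $\mathfrak a^m\sO(\widetilde D)$ comes from $\mathfrak aB$, and every element of $\mathfrak a^m\sO(\bar D')$ comes from $I$.

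Let $J$ be the group of divisors on $\bar D$ prime to $\mathfrak a$, modulo the divisors of rational functions congruent to $1$ modulo $\mathfrak a^m$. Define $J'$ in the same way for $\bar D'$. The group $J$ is divisible, because $\bar D$ is affine.

Let $\zeta$ be a primitive sixth root of unity. At most three points of a fiber share a value of $u$. So there is $v^1\in B$ which is locally constant modulo $\mathfrak a^m$, with values in $\{0,1,\zeta\}$, and which separates the pairs of $D$ above $V(\mathfrak a)$. Its difference $s_1$ satisfies $s_1^6\equiv1\pmod{\mathfrak a^m}$. The divisor of $s_1$ descends to a divisor $P_1$ on $\bar D$, and $6P_1=\operatorname{div}(s_1^6)$. Thus $P_1$ is torsion in $J$.

The map $\bar D'\to\bar D$ has degree $2(n-2)!$. Divide the class of $P_1$ by this number and pull it back to $J'$. Represent the result by a general effective divisor $P'$. It is reduced, and it maps bijectively onto its image $P$. The class of $P'$ is torsion, so $NP'$ is the divisor of a regular function congruent to $1$ modulo $\mathfrak a^m$. This function lifts to some $w\in1+I$, which proves (2). In $J$ we have $P=P_1$. So $P$ is the divisor of an anti-invariant function $s\equiv s_1\pmod{\mathfrak a^m}$. This $s$ is the difference of some $v\in v^1+\mathfrak aB$, which proves (1).
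\end{proof}

\subsection{Cancellation of the double points}

\begin{proof}[\bf Proof of Theorem~\ref{twogen}]
We apply Proposition~\ref{symbol} to the data of Lemma~\ref{torsion}. Let $\phi$ be the function on $C'$ equal to $h_2^{-1}$ on $V(h_1)$ and to $q^{-1}$ on $V(p)$. On the normalization of $C'$, it has one simple pole above each point of $P'$ and no other zero or pole.

Let $h\in A$ be the norm of $h_1p$. The curve $C=V(h)$ is reduced, contains $P$, misses $\Delta$, and has no component in $D_Y$. Since $C'\to C$ is birational, $B$ splits at the generic points of $C$. We verify the hypotheses of Theorem~\ref{localglobal} for $\sigma=(u,v)$.

\step{1} Over a field extension of $k(Y)$ splitting $B$, let $\sE$ be the set of unordered pairs of sheets. For $e\in\sE$, let $\beta_e$ be the sum of the pullbacks of $\beta$ along the orderings whose first two sheets form $e$. Lemma~\ref{tubes} gives tubes $\tau_e$ over $\sO_c$, and over $\widehat\sO_y$ for $y\in C$.

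Let $\upsilon$ be the linear path from $\sigma$ to $\sigma_0$. It keeps $u$ fixed. Over such a field the $u_i$ are distinct, so any two paths which keep $u$ fixed and have the same ends have the same class.

Consider a generic point $c$ of $C$, or a height one prime of $\widehat\sO_y$. By Proposition~\ref{symbol}, there are three cases.
\begin{enumerate}
\item[(a)] It lies over a generic point $c$ of $C$. Then $\partial\beta_e=\phi^N$ for one pair $e=e_c$, and $\partial\beta_e=1$ for the others.
\item[(b)] It lies over a generic point of $D_Y$. Let $e_0$ be the pair on which $u$ agrees. For $e\neq e_0$, we have $\partial\beta_e=1$ and $\bar\beta_e=0$. The valuation of $\partial\beta_{e_0}$ at $y$ is $N$ times that of $s$.
\item[(c)] Otherwise all $\beta_e$ are unramified, and $\upsilon$ is integral.
\end{enumerate}

\step{2} At $c$ we use the uniformizer $h$, and we put
\begin{equation}\label{series}
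m_c=m_{e_c}(\phi)+\sum_{j\geq1}\frac1{(j+1)!}\Bigl(\sum_{e\in\sE}x_e(\bar\beta_e/N)\Bigr)^jm_{e_c}(\phi)\ \in\sM.
\end{equation}
The sum is finite, because $K^M_*(F)\otimes\Q$ is anticommutative and only finitely many elements of $F^\times$ occur. By Proposition~\ref{magnus}, there is $W_c\in\sW(\sK_c)$ with $W_c(0)=m_c$. We set $\xi_c=\upsilon\cdot\gamma(W_c)$.

\step{3} Fix a closed point $y\in C$. If $y\in D_Y$, there is exactly one prime of type (b). We then choose an $N$-th root $s'$ of $\partial\beta_{e_0}$ in its residue field $k((z))$. It has the same valuation as $s$.

By (K3), there are $\alpha_e\in K_2(K_y)$ with the following tame symbols: $\phi$ at the primes of type (a) with $e_c=e$, $s'$ at the prime of type (b) if $e=e_0$, and $1$ otherwise. The element $\beta_e-N\alpha_e$ lies in the divisible group $K_2(\widehat\sO_y)$. So we may assume that $N\alpha_e=\beta_e$.

All $\alpha_e$ lie in the divisible group $K_2(K_y)^0$, except for $\alpha_{e_0}$ when $y\in P$. For every non-exceptional $e$, choose a homomorphism $\Q\to K_2(K_y)$, written $r\mapsto r\alpha_e$, which sends $1$ to $\alpha_e$.

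\step{4} At a height one prime of $\widehat\sO_y$, consider the operators
$$X_e(m,t)=\bigl(x_e(\bar\alpha_e)m+t\,m_e(\partial\alpha_e),\ 0\bigr)\quad\text{on }(\sM\otimes\Q)\oplus\Q.$$
By \eqref{action}, the element $r\alpha_e$ acts on $\sM\otimes\Q$ as $\exp(rX_e)$ acts on the hyperplane $t=1$. Write the $\alpha_e$ as sums of symbols in $f_1,\dots,f_l\in K_y^\times$. Modulo torsion, the $\bar\alpha_e$ and $\partial\alpha_e$ lie in the subring generated by the leading coefficients of the $f_i$. Hence every product of more than $l$ of the $X_e$ is zero, at every prime.

Consider the free nilpotent Lie algebra over $\Q$ of class $l+1$ on letters $X_e$, as a group under the Campbell--Hausdorff law. The element $\exp(\sum_eX_e)$ is a product of elements $\exp(rX_e)$, where $r\in\Q$, and $r\in\Z$ if $e$ is exceptional. This follows by induction along the lower central series, starting from $\prod_e\exp(X_e)$. Indeed, every nonzero bracket of length at least two contains a non-exceptional letter, which can carry the rational coefficient. In this product the exponents of each letter add up to $1$.

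Replace $\exp(rX_e)$ by $r\alpha_e$ in the product. We obtain an element $W\in\sW(K_y)$ which does not depend on the prime. At every prime, $W$ acts on $\sM\otimes\Q$ as $\exp(\sum_eX_e)$. On the quotient of $\sM$ by the summands with $j\geq1$, it acts as the translation by $\sum_em_e(\partial\alpha_e)$. These two facts determine its action on $\sM$, because the summands with $j\geq1$ are torsion free. We find:
\begin{itemize}
\item in case (a), with the uniformizer $h$, the element $W(0)$ is the image of \eqref{series};
\item in case (b), $X_e=0$ for $e\neq e_0$, and so $W(m_{e_0}(a))=m_{e_0}(as')$ for all $a$;
\item in case (c), $W(0)=0$.
\end{itemize}

\step{5} Suppose that $y\in D_Y$, and order the sheets so that $e_0=\{1,2\}$. Then $b_0=\delta/s_0$ is an equation of $D_Y$, and we use it as the uniformizer in case (b). Choose $\epsilon\in\widehat\sO_y^\times$ restricting to $s/(s_0s')$ on $D_Y$. Multiply $W$ on the right by the symbol $\{\epsilon,b_0\}$ of the $e_0$-th factor. This does not change $W(0)$ in cases (a) and (c). In case (b) we now have $W(0)=m_{e_0}(s/s_0)$.

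Write the letters of $W$ as sums of symbols, so that $\gamma(W)$ is a loop over $K_y$. We set
$$\ell_y=\upsilon\cdot\gamma(W).$$
This path ends at $\sigma_0\in V_B(\widehat\sO_y)$. By Proposition~\ref{magnus}, we have $\ell_y\sim\xi_c$ in case (a), and $\ell_y$ is integral in case (c).

In case (b), put $s=v_1-v_2$. The same proposition gives $\gamma(W)\sim\gamma_{e_0}(s/s_0,b_0)$. After the change of base point, this loop starts with the path $\tau(a,b_0)$, where $a$ runs from $1$ to $s/s_0$. The rest of the loop is integral. By \eqref{tube}, this first path keeps $u$ fixed, and at its end the second coordinates of the points $1$ and $2$ differ by $s$. So the linear path from that end to $\sigma$ is integral. By Step 1, it follows that $\gamma(W)\sim\upsilon^{-1}$. Hence $\ell_y$ is integral in case (b) also.

All hypotheses of Theorem~\ref{localglobal} hold, and the proof is complete.
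\end{proof}

Taking $\Omega_{B/A}=0$, we get a negative answer to Question~\ref{QSW} for surfaces over $k$.

\begin{corollary}\label{etale}
Every finite \'etale algebra over a smooth affine surface over $k$ is generated by two elements.
\end{corollary}

\section{Embedding of affine surfaces}

In this section $X=\Spec B$ is a smooth affine surface and $\Omega=\Omega_{B/k}$.

\begin{lemma}\label{formal}
If $M$ is a cyclic quotient of $\Omega$ of finite length, then $d\colon B\to M$ is onto.
\end{lemma}

\begin{proof}
At a point $x$ of the support, the surjection $\Omega_x\to M_x\cong\sO_x/\mathfrak q$ lifts to a vector field which does not vanish at $x$. In characteristic zero, such a vector field is surjective as an operator on $\widehat\sO_x$. The lemma follows because $B$ is dense in the product of these completions.
\end{proof}

\begin{proposition}\label{projection}
If $\Omega$ is generated by three elements, then there is a finite morphism $X\to\A^2$ such that $\Omega_{X/\A^2}$ is cyclic.
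\end{proposition}

\begin{proof}
Let $\omega_1,\omega_2,\omega_3$ generate $\Omega$.

\step{1} For $i=2,3$, replace $\omega_i$ by $\omega_i+a_i\omega_1$, where $a_i\in B$ is general. Let $g$ be a local equation of $\omega_2\wedge\omega_3$. For a nonzero tangent vector $\xi$, consider the equations
$$\omega_2(\xi)=\omega_3(\xi)=dg(\xi)=0.$$
At a solution we have $\omega_1(\xi)\neq0$, and one of $\omega_1\wedge\omega_2$ and $\omega_1\wedge\omega_3$ is nonzero. So these are three independent conditions on the $1$-jets of $a_2$ and $a_3$. Hence they hold for only finitely many tangent directions.

Put $M=\Omega/(\omega_2,\omega_3)\cong B/J$. The image $dJ\subset M$ is a submodule, and we have just shown that $M/dJ$ has finite length. By Lemma~\ref{formal}, there is $f\in B$ with $df=\omega_1$ in $M$.

The kernel $L$ of $d\colon B\to M$ is a subalgebra containing $J^2$. If $J_1$ is the annihilator of $M/dJ$, then $L+J$ contains $k+J_1^2$, which has finite codimension. So $B$ is finite over $L$. By the Artin--Tate lemma and Noether normalization, there are $\varphi,\psi\in L$ such that $B$ is finite over $k[\varphi,\psi]$.

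\step{2} Fix a nonzero bivector field. For $b\in B$, let $\theta b$ be its contraction with $db\wedge\omega_3$. Then $\theta$ is a nonzero derivation. After adding constants to $\varphi$ and $\psi$, we have $w=\psi\,\theta\varphi-\varphi\,\theta\psi\neq0$. Let $Q\in k[\varphi,\psi]$ be the norm of $w$. After rescaling $\varphi$, the leading form of $Q$ is nonzero at $(\zeta,1)$ for every root of unity $\zeta$. Put
$$f_1=f+\varphi^N-\psi^N.$$
The forms $df_1,\omega_2,\omega_3$ generate $\Omega$. We claim that, for large $N$, the ring $B$ is finite over $k[f_1,\psi]$ and $B/(\theta f_1)$ is finite over $k[f_1]$.

Consider a place of a curve in $X$ with $|f_1|\leq1$ and $r=\max(|\varphi|,|\psi|)>1$. Every element of $B$ is bounded by a power of $r$ which is independent of the place. Below, $c$ denotes constants independent of the place and of $N$. We have $|\varphi^N-\psi^N|\leq r^c$. For $N>c$, this gives $|\varphi|=|\psi|=r$, and $\varphi/\psi$ reduces to a root of unity. The first claim follows from the valuative criterion. We also get $|Q|\geq1$. If $\theta f_1$ vanishes on the curve, then
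$$N\varphi^{N-1}w=-\psi\,\theta f-N(\varphi^N-\psi^N)\,\theta\psi.$$
Since $Q\in wB$, this gives $|Q|\leq r^{c-N}$, which is impossible for large $N$. The second claim follows.

\step{3} The module $M'=\Omega/(df_1,\omega_3)$ is cyclic and is killed by $\theta f_1$. So it is finite over $k[f_1]$. The map $d\colon B\to M'$ is $k[f_1]$-linear. By Lemma~\ref{formal}, it is onto modulo each maximal ideal of $k[f_1]$. So it is onto, and there is $f'\in B$ with $df'=\omega_2$ in $M'$.

Choose $m\in k[f_1][\psi]$, monic of positive degree in $\psi$, which kills $M'$. For large $j$, put $f_2=f'+m^j$. Then $df_2=\omega_2$ in $M'$. At any place with $|f_1|\leq1<|\psi|$ we have $|f_2|>1$. Hence $(f_1,f_2)\colon X\to\A^2$ is finite, and $\omega_3$ generates $\Omega_{X/\A^2}$.
\end{proof}

\begin{theorem}\label{embedding}
A smooth affine surface $X$ over $k$ has a closed embedding in $\A^4_k$ if and only if $c_1(X)^2=c_2(X)$ in $\CH^2(X)$.
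\end{theorem}

\begin{proof}
The necessity is due to \cite{BMS89}. The normal bundle of an embedding has second Chern class $c_1^2-c_2$. This class vanishes by the self-intersection formula, because $\CH^2(\A^4)=0$.

Conversely, suppose that $c_1^2=c_2$. By Serre's splitting theorem, there is a projective module $\mathcal N$ of rank two such that $\Omega\oplus\mathcal N$ is stably free. Then $c_2(\mathcal N)=c_1^2-c_2=0$. By Murthy's splitting theorem \cite[Theorem 3.8]{Mu94}, we have $\mathcal N\cong\mathcal L\oplus B$. The module $\Omega\oplus\mathcal L$ is stably free of rank three, hence free by Bass's cancellation theorem \cite{Ba68}. So $\Omega$ is generated by three elements.

Proposition~\ref{projection} gives a polynomial subring $A=k[f_1,f_2]$ such that $B$ is finite over $A$ and $\Omega_{B/A}$ is cyclic. Since $X$ is smooth and the characteristic is zero, $B$ is locally free and generically \'etale over $A$. By Theorem~\ref{twogen}, we have $B=k[f_1,f_2,u,v]$ for some $u,v\in B$.
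\end{proof}

\end{document}
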